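\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb S^1}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\title{Moving Fourier frames and the filling area of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Riemannian isometric filling of the circle of length $2\pi$, orientable or not, has area greater than $6$. For orientable fillings of any genus that are close to the hemisphere, we obtain the sharp bound $2\pi$. We also show that the filling area conjecture is false with real coefficients, so no calibration can prove it.
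\end{abstract}

\maketitle

\section{Introduction}

Give $\T=\R/2\pi\Z$ its arclength distance. A \emph{Riemannian isometric filling} of $\T$ is a compact connected Riemannian surface $M$ with a parametrization $\gamma:\T\to\partial M$ satisfying
\[
d_M(\gamma(\theta),\gamma(\theta'))=d_{\T}(\theta,\theta').
\]
Gromov \cite{Gro} conjectured that an orientable filling has area at least $2\pi$, the area of the hemisphere. He deduced the case of disks from Pu's inequality \cite{Pu}, and genus one was settled in \cite{BCIK}. For arbitrary topology, Chen, Li and Zhong \cite{CLZ} proved the bound $14\zeta(3)/\pi\approx5.357$, and $5.40154$ in the orientable case. Z\"ust \cite{Z26} then obtained $11\pi^2/20\approx5.428$, and a bound exceeding $5.5$ by linear programming. To our knowledge these are the best earlier bounds. Our main result is the following.

\begin{theorem}\label{thm:main}
Every Riemannian isometric filling $M$ of $\T$, orientable or not, satisfies
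\[
\Area(M)\ge1.91\,\pi>6.
\]
\end{theorem}

Near the hemisphere we reach the conjectured value, in every genus. Write the equator of $S^2\subset\C\times\R$ as $\{e^{i\theta}\}$.

\begin{theorem}\label{thm:local}
There is an absolute constant $\delta>0$ with the following property. Let $M$ be an orientable Riemannian isometric filling of $\T$. Suppose that for each $p\in M$ some point $p'$ of the closed upper hemisphere satisfies
\[
|d_M(p,\gamma(\theta))-d_{S^2}(p',e^{i\theta})|\le\delta\qquad\text{for all }\theta .
\]
Then $\Area(M)\ge2\pi$.
\end{theorem}

The proof of Theorem \ref{thm:main} is a calibration argument, and no such argument can give $2\pi$. Call a compact connected oriented Riemannian surface $M$ with connected boundary a \emph{$k$-fold filling} if there is a map $\beta:\partial M\to\T$ of degree $k$ with $d_{\T}(\beta(p),\beta(p'))\le d_M(p,p')$.

\begin{theorem}\label{thm:cover}
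Every $k$-fold filling has area at least $1.91\,\pi k$. For all large $k$, some $k$-fold filling by a disk has area less than $2\pi k-\pi k^{-4}$.
\end{theorem}

This gives negative answers to \cite[Question 1]{Z21}, which is the conjecture for real rectifiable currents, and to \cite[Question 1.1]{Z26}; see Remark \ref{rem:real}.

For Theorem \ref{thm:main}, we expand the boundary distance functions in a Fourier series adapted to a point of the hemisphere. We then choose the point so that the first coefficient vanishes. This defines a map to the hemisphere with Jacobian at most $1/0.955$. For Theorem \ref{thm:local}, we double $M$ and consider odd maps to $S^2$. If $\Area(M)<2\pi$, a parity argument lets us lower the energy of a nearly minimizing map by a fixed amount. For Theorem \ref{thm:cover}, we perturb the equator by a third harmonic whose phase turns once as one goes $k$ times around the pole.

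The antipodally odd part of the distance functions and the use of degree modulo $2$ are taken from \cite{CLZ}, where the Fourier frame is fixed. Defining a map by a balancing condition is the barycenter method of Besson, Courtois and Gallot \cite{BCG}. Burago and Ivanov \cite{BI10,BI13} used such projections for filling problems near flat and hyperbolic metrics.

The closest predecessor of Theorem \ref{thm:local} is \cite{Z21}. It gives $2\pi-C\delta^\xi$, for each $1<\xi<2$, for currents that are $\delta$-close to the hemisphere and agree with it on a fixed collar. For Holmes--Thompson area in normed spaces, Burago and Ivanov \cite{BI02} found that multiple covers can be cheaper to fill. Our example was suggested by the two-form in Ivanov's proof for Finsler disks \cite{Iva}, which assigns to the third harmonic three times its area.

We do not prove Gromov's conjecture. It remains open for fillings of genus at least two that are far from the hemisphere.

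Section \ref{sec:frame} sets up the moving frame. Sections \ref{sec:universal}, \ref{sec:local} and \ref{sec:cover} prove the three theorems in order.

\section{Distance Functions in a Moving Frame}\label{sec:frame}

\subsection{Homogeneous functions}
Put $u_\theta=d_M(\cdot,\gamma(\theta))$ and $a_\theta=(u_\theta-u_{\theta+\pi})/2$. Then $a_\theta(p)$ is $1$-Lipschitz in each variable, $a_{\theta+\pi}=-a_\theta$, and $a_\theta(\gamma(\theta'))=d_{\T}(\theta,\theta')-\pi/2$.

Fix $0<\varrho<1$ and identify $\R^2$ with $\C$. Let $\mathcal G$ be the set of odd $\varrho$-Lipschitz functions on $\R^2$ that are homogeneous of degree one. It is compact for uniform convergence on the unit circle. For $p\in M$ define
\[
G_p(re^{i\theta})=-\varrho\,r\sin a_\theta(p).
\]
Then $G_p\in\mathcal G$, and wherever the derivative exists,
\begin{equation}\label{eq:G}
|\nabla_pG_p(x)|^2\le|x|^2-G_p(x)^2 .
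\end{equation}
On the boundary, $G_{\gamma(\theta)}(x)=\varrho e^{i\theta}\cdot x$.

\subsection{The moving frame}
For $b$ in the open unit disk $\mathbb D$, set
\[
\sigma=|b|,\quad h=\sqrt{1-\sigma^2},\quad c=0.7,\quad\kappa=c\sigma,\quad s=\sigma-\kappa,\quad\lambda=\kappa s/2 .
\]
We give $\mathbb D$ the metric of the hemisphere through $b\mapsto(b,h)$. Define a linear map $T_b(x,z)=(y,u)$ of $\R^2\times\R$ by
\[
u=\frac{z-b\cdot x}{h},\qquad y=x-\frac{(b\cdot x)\,b}{1+h}-c\,u\,b .
\]
For $c=1$ this would be a Lorentz boost. The construction commutes with rotations, so we compute at real $b=\sigma$. There $y_1=hx_1-\kappa u$ and $y_2=x_2$. Hence $\det T_b=1$ and
\begin{equation}\label{eq:cone}
|x|^2-z^2=(y_1-su)^2+y_2^2-u^2 .
\end{equation}

\begin{lemma}\label{lem:graph}
For $G\in\mathcal G$, the map $T_b$ carries the graph of $G$ to the graph of an odd Lipschitz function $g$, homogeneous of degree one. If $b=\sigma$, then almost everywhere
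\[
m:=1+\kappa\,\partial_1g>0,\qquad|\nabla g|^2\le(1-s\,\partial_1g)^2 .
\]
If moreover $\sigma>\varrho$, then $\partial_1g<0$ almost everywhere.
\end{lemma}

\begin{proof}
On the graph, $\partial y_1/\partial x_1=h-\kappa(\partial_1G-\sigma)/h\ge(1-\sigma)/h$. So $x\mapsto y$ is bi-Lipschitz, and $m=h\,\partial x_1/\partial y_1>0$. Differentiating $G(x(y))=hg+\sigma x_1$ gives
\[
\partial_1G=\sigma+h^2\partial_1g/m,\qquad\partial_2G=h\,\partial_2g/m .
\]
Thus $|\nabla G|\le1$ is equivalent to $|\nabla g|^2\le(m-\sigma\partial_1g)^2$. The first formula also gives the last assertion.
\end{proof}

Write $\av{\cdot}$ for the mean over $y=\xi=e^{i\phi}$, and put $g_n=\av{g\xi^n}$. These coefficients vanish for even $n$, and sums below run over odd indices. If $F$ is homogeneous of degree $l$, integration by parts gives $\av{\partial_jF}=(l+1)\av{y_jF}$. In particular,
\begin{equation}\label{eq:parts}
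\av{\partial_1g}=2\re g_1,\qquad\av{\xi^2\partial_1g}=2g_3 .
\end{equation}

Define $B(b,G)=g_1$. Since $\det T_b=1$, a change of variables gives
\begin{equation}\label{eq:B}
B(b,G)=\frac1{2\pi}\int_0^{2\pi}\int_{b\cdot e^{i\theta}}^{G(e^{i\theta})}\frac y{|y|^4}\,dz\,d\theta,\qquad(y,u)=T_b(e^{i\theta},z).
\end{equation}
By \eqref{eq:cone}, $y\ne0$ when $|z|\le1$. So $B$ extends to a smooth function on the product of $\mathbb D$ with the open unit ball of $C(\T)$.

\subsection{Derivatives at a zero}
Set
\[
X=\av{g^2},\qquad Y=\av{g^2\xi^2},\qquad C=\av{g^3\cos\phi},
\]
and define a real-linear map $L:\C\to\C$ and a number $N$ by
\begin{align*}
L\zeta&=\bigl(1-(c+\lambda)X-2\lambda Y\bigr)\zeta-\bigl(2sg_3+\lambda X+2(c+\lambda)Y\bigr)\bar\zeta,\\
N&=1-(1-s^2+2\lambda)X-4\lambda\re Y-\tfrac43\kappa(1-s^2)C .
\end{align*}

\begin{proposition}\label{prop:der}
Suppose that $b=\sigma$ and $B(b,G)=0$. Then $\av m=1$, $\av{m\xi^2}=2\kappa g_3$, and
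\begin{equation}\label{eq:W}
(1-s^2)\sum_{n\ge3}2(n^2+1)|g_n|^2\le1 .
\end{equation}
The derivative of $B$ in the direction $\dot b=h^2\zeta_1+ih\zeta_2$ is $-\frac12L\zeta$, where $\zeta=\zeta_1+i\zeta_2$.

If $G=G_p$, and $a_\theta$ is differentiable at $p$ for almost every $\theta$, then the derivative of $B$ in a direction $v\in T_pM$ is $h^{-1}\av{m\,\xi\,W\cdot v}$. Here $W(\phi)\in T_pM$ satisfies $\av{m|W|^2}\le N$.
\end{proposition}

\begin{proof}
The identities for $m$ follow from \eqref{eq:parts}. Averaging the inequality in Lemma \ref{lem:graph} gives $\av{|\nabla g|^2}\le1+s^2\av{|\nabla g|^2}$, which is \eqref{eq:W}.

Put $\eta=(c+\lambda)\zeta+\lambda\bar\zeta$. Differentiating $T_b$ at fixed $(x,z)$ yields
\[
\dot u=-\zeta\cdot y+s\zeta_1u,\qquad\dot y=-s\,(\zeta\cdot y)-u\eta-\frac{\sigma\zeta_2}{1+h}\,iy .
\]
The graph therefore varies by
\[
\dot g=\dot u-\nabla g\cdot\dot y=-\zeta\cdot y+s\zeta_1g+s(\zeta\cdot y)\partial_1g+g\,\eta\cdot\nabla g+\frac{\sigma\zeta_2}{1+h}\,\partial_\phi g .
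\]
Multiply by $-2\xi$ and average. The second and fifth terms give multiples of $g_1=0$. For the others, use \eqref{eq:parts} and the identities
\[
2\xi(\zeta\cdot\xi)=\zeta+\bar\zeta\xi^2,\qquad\av{\xi\,\eta\cdot\nabla(g^2)}=X\eta+2Y\bar\eta .
\]
The result is $\zeta-2sg_3\bar\zeta-X\eta-2Y\bar\eta=L\zeta$. For nonsmooth $G$ the formula follows by mollifying in $\theta$, since no derivative of $g$ remains in it.

Let $x(\xi)$ be the point corresponding to $y=\xi$ on the graph. Along the graph, $|x(\xi)|^2d\theta=h^{-1}m\,d\phi$. Differentiating \eqref{eq:B} under the integral gives the stated derivative in $p$, with $W=\nabla_pG_p(x(\xi))$. By \eqref{eq:G} and \eqref{eq:cone},
\[
|W|^2\le1-2sg\cos\phi-(1-s^2)g^2 .
\]
Multiply by $m$ and average. Since $\av{2y_1g\,\partial_1g}=X+2\re Y$ and $\av{g^2\partial_1g}=\frac43C$, the right side becomes $N$.
\end{proof}

\section{The Universal Area Bound}\label{sec:universal}

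\begin{lemma}\label{lem:num}
If $g_1=0$ and \eqref{eq:W} holds, then $N>0.81$ and
\[
\det L\ge0.955\,N\,(1-2\kappa^2|g_3|^2)>0 .
\]
\end{lemma}

\begin{proof}
Put $t_n=|g_n|$, $S=\sum_{n\ge5}t_n^2$ and $U=t_3^2+S=X/2$. By \eqref{eq:W}, we have $\sum2(n^2+1)t_n^2\le1.1$, so $20U+32S\le1.1$. Hence
\[
t_3^2\le0.055,\qquad X\le0.11,\qquad\sqrt{US}\le0.022 .
\]
The Cauchy--Schwarz inequality and $\sum_{n\ge5}(n^2+1)^{-1}<1/8$ give
\begin{equation}\label{eq:l1}
\Bigl(t_3+\sum_{n\ge5}t_n\Bigr)^2\le0.124,\qquad\Bigl(2t_3+\sum_{n\ge5}t_n\Bigr)^2\le0.289 .
\end{equation}
In terms of coefficients,
\[
Y=2\sum_{n\ge5}g_n\bar g_{n-2},\qquad C=3\re\sum_{j,l\ge3}\bar g_j\bar g_l\,(g_{j+l-1}+g_{j+l+1}).
\]
Thus $|Y|\le2\sqrt{US}\le X$. By Young's convolution inequality, $|C|\le6\sqrt{0.124\,US}\le0.047$. It follows that
\[
N\ge1-1.12X-0.42|Y|-0.85|C|>0.81 .
\]

Expanding the determinant and inserting $c=0.7$, we find
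\begin{align*}
\det L-0.955N={}&0.045-(0.445+0.0954\sigma^2)X-0.0189\sigma^2\re Y-0.126\sigma^3X\re g_3\\
&-0.36\sigma^2t_3^2+(0.49+0.147\sigma^2)(X^2-4|Y|^2)-K,
\end{align*}
where
\[
K=c_2\re(\bar g_3Y)-\tfrac13c_1C,\qquad c_1=2.674\,\sigma(1-0.09\sigma^2),\qquad c_2=\sigma(1.68+0.252\sigma^2).
\]
We estimate the terms other than $K$ as follows.
\begin{itemize}
\item By \eqref{eq:W}, $0.045\ge(0.09-0.0081\sigma^2)\sum(n^2+1)t_n^2$.
\item The next three terms add up to at least $-(0.445+0.144\sigma^2)X$.
\item $X^2-4|Y|^2\ge4U(U-4S)=4t_3^4-4S(2t_3^2+3S)\ge4t_3^4-0.44S$.
\end{itemize}
Let $\Delta=\det L-0.955N(1-2\kappa^2t_3^2)$. Since $1.91\kappa^2N\ge0.758\sigma^2$, these estimates give
\begin{align*}
\Delta+K\ge{}&(0.01+0.029\sigma^2)t_3^2+(1.96+0.588\sigma^2)t_3^4\\
&+\sum_{n\ge5}\bigl(0.0819(n^2+1)-1.459\bigr)t_n^2 .
\end{align*}
As $t_3^2\ge18t_3^4$, we conclude that
\begin{equation}\label{eq:budget}
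\Delta+K\ge(2.14+1.11\sigma^2)t_3^4+0.67t_5^2+2.63t_7^2+5.25\sum_{n\ge9}t_n^2 .
\end{equation}

It remains to bound $K$. We have $K=\re\sum_{n\ge5}g_n\bar K_n$, where
\[
K_n=2c_2\,g_3g_{n-2}-c_1\sum_{j,l\ge3,\ j+l=n\pm1}g_jg_l .
\]
For $0\le\sigma\le1$,
\[
0\le c_2\le c_1\le2.44,\qquad|2c_2-c_1|\le1.44\sigma,\qquad2(c_1-c_2)\le1.1 .
\]
Therefore $|K_5|\le1.44\sigma t_3^2$ and $|K_7|\le2.44t_3^2+1.1t_3t_5$. The latter gives $|K_7|^2\le7.2t_3^4+0.4t_5^2$.

For $n\ge9$ we have $|K_n|\le2.44(H_{n-1}+H_{n+1})$, where $H_i=\sum_{j+l=i}t_jt_l$ with $j,l\ge3$. The sequence $(H_i)_{i\ge8}$ is the convolution of $(2t_3,t_5,t_7,\dots)$ with $(t_5,t_7,\dots)$. By Young's inequality and \eqref{eq:l1},
\[
\sum_{n\ge9}|K_n|^2\le4\cdot2.44^2\cdot0.289\,S\le6.9\,S .
\]
Now apply $t_n|K_n|\le w_nt_n^2+|K_n|^2/(4w_n)$ with $w_5=0.25$, $w_7=2.2$, and $w_n=4.8$ for $n\ge9$. We obtain
\[
K\le(0.82+2.08\sigma^2)t_3^4+0.66t_5^2+2.56t_7^2+5.16\sum_{n\ge9}t_n^2 .
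\]
Comparison with \eqref{eq:budget} shows that $\Delta\ge0$.
\end{proof}

\begin{proposition}\label{prop:map}
For each $G\in\mathcal G$, the function $B(\cdot,G)$ has exactly one zero in $\mathbb D$. This zero has modulus at most $\varrho$ and depends continuously on $G$. Denote the zero of $B(\cdot,G_p)$ by $\Pi(p)$. Then $\Pi$ is Lipschitz, $\Pi(\gamma(\theta))=\varrho e^{i\theta}$, and the Jacobian of $\Pi$ for the hemisphere metric is at most $1/0.955$ almost everywhere.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:graph} and \eqref{eq:parts}, we have $B(b,G)\cdot b<0$ for $\varrho<|b|<1$. So $B(\cdot,G)$ has degree one on these circles. By Proposition \ref{prop:der} and Lemma \ref{lem:num}, every zero is nondegenerate of index one. Hence there is exactly one zero. By the implicit function theorem it is locally a smooth function of $G\in C(\T)$, so $\Pi$ is Lipschitz. If $G(x)=b\cdot x$, then $T_b$ gives $g=0$. This identifies the boundary values.

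By the theorems of Rademacher and Fubini, Proposition \ref{prop:der} applies at almost every $p$. Rotate so that $\Pi(p)=\sigma$. In an orthonormal frame for the hemisphere metric, the vector $h^2\zeta_1+ih\zeta_2$ has coordinates $h\zeta$. Implicit differentiation therefore gives
\begin{equation}\label{eq:dPi}
L\,d\Pi(v)=2\av{m\,\xi\,W\cdot v}.
\end{equation}
By the Cauchy--Schwarz inequality for Gram determinants,
\[
|\det L\,\det d\Pi|\le\sqrt{\det(2\av{m\,\xi\otimes\xi})\,\det(2\av{m\,W\otimes W})}\le\sqrt{1-4\kappa^2|g_3|^2}\;N .
\]
The right side is at most $(1-2\kappa^2|g_3|^2)N$, and Lemma \ref{lem:num} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The image of $\Pi$ contains every $b$ with $|b|<\varrho$. Otherwise $(\Pi-b)/|\Pi-b|$ would extend a map of degree one from $\partial M$ to $M$, although $\partial M$ is null-homologous modulo $2$. The area formula gives
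\[
2\pi\bigl(1-\sqrt{1-\varrho^2}\bigr)\le\Area(M)/0.955 .
\]
Let $\varrho\to1$.
\end{proof}

\section{The Sharp Bound near the Hemisphere}\label{sec:local}

Assume throughout this section that $M$ is orientable and $\Area(M)<2\pi$. Glue two copies of $M$ by the antipodal map of the boundary. This gives a closed oriented surface $\Sigma$ of area less than $4\pi$. It has an orientation-reversing isometric involution $\tau$ that exchanges the two halves. A map $F$ on $\Sigma$ is \emph{odd} if $F\circ\tau=-F$.

Extend $a_\theta$ oddly to $\Sigma$ and put $f_\theta=a_\theta+\pi/2$. For $x,x'$ in the same half, let $d(x,x')=\max_\theta|f_\theta(x)-f_\theta(x')|$. For $x,x'$ in opposite halves, let $d(x,x')=\min_\theta(f_\theta(x)+f_\theta(x'))$. Since $d(x,\gamma(\theta))=f_\theta(x)$, this is the pseudometric obtained by gluing the halves along $\T$. It is $\tau$-invariant, $d\le d_\Sigma$, and $d(x,\tau x)=\pi$. For the round sphere, the same formulas give the spherical distance.

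For a Lipschitz map $P:\Sigma\to S^2$, write $dP(v)=\alpha v+\mu\bar v$ in oriented orthonormal frames. If $P$ has degree one, then
\begin{equation}\label{eq:E}
\int_\Sigma(|\alpha|^2-|\mu|^2)=4\pi,\qquad E(P):=\frac12\int_\Sigma|dP|^2=4\pi+2\int_\Sigma|\mu|^2 .
\end{equation}

\subsection{An approximate isometry}

\begin{lemma}\label{lem:P0}
For every $\varepsilon>0$ there is $\delta>0$ such that, under the hypothesis of Theorem \ref{thm:local}, some odd Lipschitz map $P_0:\Sigma\to S^2$ of degree one satisfies
\[
E(P_0)\le4\pi+\varepsilon,\qquad|d(x,x')-d_{S^2}(P_0x,P_0x')|\le\varepsilon\quad\text{for all }x,x'.
\]
\end{lemma}

\begin{proof}
Fix $\varrho$ close to $1$. As $\delta\to0$, each $G_p$ becomes uniformly close to the linear function $\varrho b'\cdot x$, where $b'$ is the horizontal part of $p'$. By continuity on the compact set $\mathcal G$, both $\Pi(p)-\varrho b'$ and $g$ tend to zero uniformly. Hence $L\to I$ and $N\to1$. Then \eqref{eq:dPi} and the Cauchy--Schwarz inequality give $\frac12|d\Pi|^2\le1+o(1)$.

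Compose $\Pi$ with the radial stretch of the cap $\{|b|\le\varrho\}$ onto the hemisphere, and extend oddly. The stretch has Lipschitz constant close to $1$ and moves points only slightly. This gives the energy bound. It also shows that $f_\theta$ is uniformly close to $d_{S^2}(P_0(\cdot),e^{i\theta})$, which gives the distance bound.
\end{proof}

\subsection{Potentials and the first variation}
Let $P:\Sigma\to S^2$ be smooth, odd and of degree one. Let $q$ be a regular value, with preimages $x_1,\dots,x_n$ and Jacobian signs $\epsilon_1,\dots,\epsilon_n$.

\begin{lemma}\label{lem:match}
There is an odd function $F_q$, $1$-Lipschitz for $d$, with $\sum_i\epsilon_iF_q(x_i)\ge\pi/2$.
\end{lemma}

\begin{proof}
Put $z_i=x_i$ if $\epsilon_i=1$, and $z_i=\tau x_i$ otherwise. By Kantorovich duality for the assignment problem, there are a $1$-Lipschitz function $F$ and a permutation $\omega$ with
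\[
\sum_i\bigl(F(z_i)-F(\tau z_i)\bigr)=\sum_id(z_i,\tau z_{\omega(i)}).
\]
Since $n$ is odd, $\omega$ has a cycle $(i_1\cdots i_l)$ of odd length. Its terms add up to the length of the chain $z_{i_1},\tau z_{i_2},z_{i_3},\dots,z_{i_l},\tau z_{i_1}$, which is at least $\pi$. Take for $F_q$ the odd part of $F$.
\end{proof}

When $n=1$ we choose $F_q=\frac12\bigl(d(\cdot,\tau x_1)-d(\cdot,x_1)\bigr)$. Always $|F_q|\le\pi/2$. The admissible functions form a compact set with closed graph over the regular values, so $F_q$ can be chosen measurably in $q$. With $\avg_q$ denoting the mean over $S^2$, define
\[
Z=\frac8\pi\avg_q(F_q\,q),\qquad R=Z\cdot P,\qquad P_t=\frac{P+tZ}{|P+tZ|}.
\]
The map $Z:\Sigma\to\R^3$ is odd, bounded and Lipschitz, with absolute constants.

\begin{proposition}\label{prop:descent}
If $R\ge3/4$ on $\Sigma$, then
\[
\frac d{dt}\Big|_{t=0}E(P_t)\le-\frac32\bigl(4\pi-\Area(\Sigma)\bigr).
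\]
\end{proposition}

\begin{proof}
Fix $x$, and write $q=P(x)\cos\rho+\xi\sin\rho$ with $\xi$ a unit tangent vector at $P(x)$. In complex notation,
\[
2\avg_\xi\bigl(dF_q(v)\,\xi\bigr)=A_\rho v+A'_\rho\bar v,\qquad A_\rho=\avg_\xi(\overline{\nabla F_q}\,\xi),\quad A'_\rho=\avg_\xi(\nabla F_q\,\xi).
\]
Bessel's inequality gives $|A_\rho|^2+|A'_\rho|^2\le1$. Let $[\,\cdot\,]$ be the mean over $\rho\in[0,\pi]$, and put $w=2\sin^2\rho$. Then $[w]=1$ and $[w^2]=3/2$.

Let $\varphi_q$ be the longitude around the axis through $q$, oriented positively about $q$. Stokes' theorem, oddness and Lemma \ref{lem:match} give
\[
-\int_\Sigma dF_q\wedge P^*d\varphi_q=4\pi\sum_i\epsilon_iF_q(x_i)\ge2\pi^2 .
\]
At $P(x)$, the form $d\varphi_q$ is dual to $-i\xi/\sin\rho$. Averaging over $q$ therefore yields
\begin{equation}\label{eq:pair}
\int_\Sigma\re\bigl(\bar\alpha[A]-\bar\mu[A']\bigr)\ge4\pi .
\end{equation}

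The part of $dZ(v)$ tangent to $S^2$ at $P(x)$ is $[wA]v+[wA']\bar v$. So the first variation of $\mu$ is $[wA']-R\mu$, up to a rotation of the frame. By \eqref{eq:E},
\[
\dot E=4\int_\Sigma\bigl(\re(\bar\mu[wA'])-R|\mu|^2\bigr).
\]
Now expand the inequality $[\,|A-\alpha|^2+|A'-(\frac43w-1)\mu|^2\,]\ge0$, using $[(\frac43w-1)^2]=1$. This gives
\[
1\ge2\re\bigl(\bar\alpha[A]-\bar\mu[A']\bigr)-(|\alpha|^2-|\mu|^2)+\tfrac83\bigl(\re(\bar\mu[wA'])-\tfrac34|\mu|^2\bigr).
\]
Integrate, and use \eqref{eq:pair}, \eqref{eq:E} and $R\ge3/4$. We obtain $\Area(\Sigma)\ge4\pi+\frac23\dot E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $r$ be a small absolute constant, and apply Lemma \ref{lem:P0} with $\varepsilon=r^2$. All implied constants below are absolute. Let $\mathcal C$ be the set of odd Lipschitz maps $P:\Sigma\to S^2$ with $\max|P-P_0|<r$. They all have degree one. By equivariant mollification, we can choose a smooth $P\in\mathcal C$ whose energy is as close as we like to $\inf_{\mathcal C}E$.

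By \eqref{eq:E} we may assume $\int|\mu|^2\le r^2$. A regular value with several preimages has a preimage of negative Jacobian. Such values therefore cover area at most $r^2$. Set $V(q)=0$ for them. If $q$ has a single preimage $x_1$, let $V(q)$ be the tangential part of $q-P_0(x_1)$. Then $|V|\le r$.

Fix $x$, put $p=P_0(x)$, and write $q=p\cos\rho+\xi\sin\rho$. Let $V_1$ and $V_2$ be the components of $V(q)$ along $\partial q/\partial\rho$ and $i\xi$. For values with a single preimage,
\[
F_q(x)=\frac\pi2-\rho+V_1+O(r^2/\sin\rho).
\]
Since $\avg_q((\frac\pi2-\rho)q)=\frac\pi8p$, we get $Z(x)=p+O(r)$. In particular $R\ge3/4$. The part of $Z(x)$ tangent at $p$ is
\[
Z^\top=\frac8\pi\avg_q(V_1\sin\rho\;\xi)+O(r^2).
\]
Put $\Omega=\frac32\avg_q(q\times V)$. This vector does not depend on $x$, and
\[
\Omega\times p=\frac32\avg_q(V_1\,\xi+V_2\cos\rho\;i\xi).
\]
Test the difference against a unit vector and apply the Cauchy--Schwarz inequality. This gives
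\[
|Z^\top-\Omega\times p|\le r\Bigl(\frac12\avg_q\Bigl(\bigl(\tfrac8\pi\sin\rho-\tfrac32\bigr)^2+\tfrac94\cos^2\rho\Bigr)\Bigr)^{1/2}+O(r^2).
\]
The square root equals $\bigl(\frac{64}{3\pi^2}-\frac32\bigr)^{1/2}<0.82$.

Let $\widetilde P_t$ be $P_t$ followed by the rotation generated by $-t\Omega$. Then
\[
\widetilde P_t-P_0=(1-t)(P-P_0)+t(Z^\top-\Omega\times P_0)+O(tr^2+t^2).
\]
Hence $\widetilde P_t\in\mathcal C$ for $0<t\le r^2$, provided $r$ is small. By Proposition \ref{prop:descent},
\[
E(\widetilde P_t)=E(P_t)\le E(P)-\tfrac32t\bigl(4\pi-\Area(\Sigma)\bigr)+O(t^2).
\]
A suitable $t$ lowers the energy by an amount independent of $P$. This contradicts the choice of $P$.
\end{proof}

\section{Multiple Covers}\label{sec:cover}

We now prove Theorem \ref{thm:cover}. For a $k$-fold filling, put
\begin{equation}\label{eq:ku}
u_\theta(p)=\min_{p'\in\partial M}\bigl(d_M(p,p')+d_{\T}(\beta(p'),\theta)\bigr).
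\end{equation}
This function is $1$-Lipschitz in each variable and equals $d_{\T}(\beta(p),\theta)$ on $\partial M$. Sections \ref{sec:frame} and \ref{sec:universal} apply unchanged, and $\Pi=\varrho e^{i\beta}$ on $\partial M$. Almost every $b$ with $|b|<\varrho$ then has at least $k$ preimages. This proves the lower bound.

The notation in the rest of the section is independent of the earlier sections.

\subsection{The surface}
Let $k\to\infty$, and put
\[
\nu=1/k,\qquad\varepsilon=\nu^2,\qquad y_0=16\varepsilon,\qquad r_0=\nu^{3/4}\varepsilon .
\]
Write $X(\vartheta,y)=(e^{i\vartheta}\cos y,\sin y)\in S^2$. For $|w|\le2\varepsilon$ define a curve $\Gamma_w$ by
\[
\eta+i\tilde\eta=we^{-3i\theta},\qquad\psi=\theta-\tfrac32\eta\tilde\eta,\qquad\Gamma_w(\theta)=X(\psi,\eta).
\]
Note that $\Gamma_w(\theta+\pi)=-\Gamma_w(\theta)$. We build a disk $M$ from three pieces, together with continuous maps $X:M\to S^2$ and $w:M\to\C$. Here $\vartheta\in\R/2\pi k\Z$, and we write $W=we^{-3i\vartheta}$.

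The \emph{main part} is $y_0\le y\le\pi/2-r_0$, with $w=\varepsilon(\cot y)^\nu e^{i\nu\vartheta}$. There $|w|=\varepsilon(1+o(1))$ uniformly.

The \emph{cap} is $|z|\le1$, attached along $y=\pi/2-r_0$ by $z=e^{i\nu\vartheta}$. On it $w=\varepsilon(\tan r_0)^\nu z$, and $X$ is the image of $r_0z^k$ under the exponential map at the north pole.

The \emph{collar} lies below $y=y_0$, with $w=\varepsilon(\cot y_0)^\nu e^{i\nu\vartheta}$. Let $\beta(\vartheta)$ be the solution $\theta$ of $\psi=\vartheta$. Then $\beta=\vartheta+O(\varepsilon^2)$, $\beta'=1+O(\varepsilon^2)$, and $\beta$ has degree $k$. The collar ends at the curve $X=\Gamma_w(\beta)$, on which $y=\re W+O(\varepsilon^3)$. This curve is $\partial M$.

Define $f_\theta=d_{S^2}(X,\Gamma_w(\theta))$ on $M$. We choose a metric on each piece so that every $f_\theta$ is $1$-Lipschitz.

\subsection{The metric}
On the main part and the collar, away from the points where $X=\pm\Gamma$, write $X\times\Gamma/\sin f_\theta=(i\mu,n)\in\C\times\R$. This unit vector is orthogonal to $X$ and $\Gamma$. So there are real numbers $t_0,t$ with
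\begin{equation}\label{eq:mu}
\mu=e^{i\vartheta}(t_0+in\tan y)=e^{i\psi}(t+in\tan\eta).
\end{equation}
The first variation of distance is $df_\theta=(i\mu,n)\cdot(\Gamma\times d\Gamma-X\times dX)$. That is,
\begin{equation}\label{eq:df}
df_\theta=V+Q,\qquad V=t_0\,dy-n\,d\vartheta,\qquad Q=n\,d\psi-t\,d\eta .
\end{equation}
In the round coframe $(dy,\cos y\,d\vartheta)$, the covector $V=(V_1,V_2)=(t_0,-n/\cos y)$ has length one. We identify it with a vector. The map $\zeta\mapsto\bar\zeta^2/\zeta$ is Lipschitz and $|n|\le\cos y$, so \eqref{eq:mu} gives
\begin{equation}\label{eq:near}
te^{-3i\theta}-t_0e^{-3i\vartheta}=O(|\sin y|+\varepsilon).
\end{equation}

\emph{The main part.} Put $\ell=\sin y\cos y$. Then
\begin{gather*}
d(\eta+i\tilde\eta)=\nu we^{-3i\theta}\Bigl(i\,d\vartheta-\frac{dy}\ell\Bigr),\qquad\Bigl(i\,d\vartheta-\frac{dy}\ell\Bigr)(V)=-\frac{\mu e^{-i\vartheta}}\ell,\\
d\psi=-3\eta\,d\tilde\eta+\tfrac32\nu|w|^2d\vartheta .
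\end{gather*}
Apply the identity $(t-3iu)(t+iu)=(t-iu)^2+4u^2$ with $u=n\tan\eta$. It gives
\[
(t-3in\eta)\,\mu e^{-3i\theta}=\bar\mu^2+O(\varepsilon^2).
\]
Also $\bar\mu=e^{-i\vartheta}(V_1+iV_2\sin y)$. Combining these formulas, we find
\[
Q(V)=\frac\nu\ell\re\bigl(W(V_1+iV_2\sin y)^2\bigr)-\frac32\nu|w|^2V_2^2+O(\nu\varepsilon^3/\ell).
\]
The first two terms form a quadratic form $V\cdot HV$, with $H$ symmetric and independent of $\theta$.

We have $H_{11}=\nu\re W/\ell$, and the other entries are $O(\nu\varepsilon/\cos y)$. Thus $|H|=O(\nu\varepsilon/\ell)=o(1)$. The first component of $Q$ is $\nu t\eta/\ell+O(\nu\varepsilon^2/\ell)$, and the second is $O(\nu\varepsilon/\cos y)$. By \eqref{eq:near}, it follows that $Q-HV=O(\nu\varepsilon/\cos y)$. Therefore
\[
|(I+H)^{-1}df_\theta|=|V+(I+H)^{-1}(Q-HV)|\le1+e_1,\qquad e_1=\frac{C\nu^2\varepsilon^2}{\ell\cos y}=o(1),
\]
with an absolute constant $C$.

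Give a tangent vector $v$ the length $(1+e_1)|(I+H)v|$. Then $|df_\theta|\le1$. The area density relative to the round metric is $1+\operatorname{tr}H+O(e_1)$. Since $\int W\,d\vartheta=0$, the trace contributes $-3\pi\varepsilon^2(1+o(1))$ to the area. The error term contributes $O(\nu\varepsilon^2\log(1/\varepsilon))=o(\varepsilon^2)$. So the main part has area at most
\[
2\pi k(1-\sin y_0)-3\pi\varepsilon^2+o(\varepsilon^2).
\]

\emph{The collar.} Here $d\eta=-\nu\tilde\eta\,d\vartheta$ and $d\psi=O(\varepsilon^2)\,d\vartheta$. By \eqref{eq:df} and \eqref{eq:near},
\[
df_\theta=t_0(dy+\nu\im W\,d\vartheta)-n\,d\vartheta+O(\varepsilon^2)\,d\vartheta,\qquad t_0^2+n^2\le1 .
\]
Use the metric $(1+C\varepsilon^2)^2\bigl((dy+\nu\im W\,d\vartheta)^2+d\vartheta^2\bigr)$. For large $C$ we have $|df_\theta|\le1$ and $|d\beta|\le1$. The area is $2\pi ky_0+O(k\varepsilon^3)=2\pi k\sin y_0+o(\varepsilon^2)$.

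\emph{The cap.} By the triangle inequality,
\[
|df_\theta|\le|dX|+|d\Gamma|\le\bigl(kr_0|z|^{k-1}+(1+o(1))\varepsilon\bigr)|dz| .
\]
Take the right side as the length element. The area is
\[
\pi kr_0^2+O(r_0\varepsilon)+(1+o(1))\pi\varepsilon^2=\pi\varepsilon^2+o(\varepsilon^2).
\]

Finally, choose a smooth metric on $M$ that dominates these three and adds $o(\varepsilon^2)$ to the area. Then
\[
\Area(M)\le2\pi k-(2\pi+o(1))k^{-4}.
\]

\subsection{The boundary distances}
Fix a point with $y=y_0$. There $|\mu|\ge\sin y_0\ge15\varepsilon$, $|t|\le|\mu|$ and $|n|\le1-|\mu|^2/2$. Hence
\[
|\partial_\theta f_\theta|=|n\,\partial_\theta\psi-t\,\partial_\theta\eta|\le1+18\varepsilon^2+6\varepsilon|\mu|-|\mu|^2/2\le1 .
\]
Since $f_{\theta+\pi}=\pi-f_\theta$, at such a point we have
\[
f_\theta+f_{\theta'}=\pi+f_\theta-f_{\theta'+\pi}\ge\pi-d_{\T}(\theta,\theta'+\pi)=d_{\T}(\theta,\theta').
\]

Consider a path between $p,p'\in\partial M$, and put $\theta=\beta(p)$ and $\theta'=\beta(p')$. If the path stays in the collar, its length is at least $d_{\T}(\theta,\theta')$, because $|d\beta|\le1$. Otherwise it passes through a point $x$ with $y=y_0$. As $f_\theta(p)=f_{\theta'}(p')=0$, its length is at least $f_\theta(x)+f_{\theta'}(x)\ge d_{\T}(\theta,\theta')$. So $M$ is a $k$-fold filling, and Theorem \ref{thm:cover} is proved. \qed

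\begin{remark}\label{rem:real}
The functions \eqref{eq:ku} define a $1$-Lipschitz map $p\mapsto(a_\theta(p))_\theta$ from this disk into the injective hull of $\T$. Push the disk forward and divide by $k$. The result is a real rectifiable current with boundary $\T$ and inscribed Riemannian mass less than $2\pi$. This answers \cite[Question 1]{Z21}.

The Ambrosio--Kirchheim mass is no larger, and it does not increase under coordinate projections. So the filling masses in \cite[Question 1.1]{Z26} stay bounded away from $2\pi$.

A proof of Gromov's conjecture must therefore use integrality. In Section \ref{sec:local} it enters through the odd cycle in Lemma \ref{lem:match}.
\end{remark}

\end{document}
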